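\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\DF}{DF}
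\DeclareMathOperator{\MA}{MA}

\title{K-polystable polarised smooth Fano varieties with non-reductive automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large dimension, we construct a smooth Fano variety $X$ and an ample $\Q$-divisor $L$ such that $(X,L)$ is K-polystable and $\Aut(X)$ is not reductive. Thus the Matsushima theorem of Abban, Cascini and Cheltsov does not extend to all dimensions, and the Yau--Tian--Donaldson conjecture for arbitrary polarisations fails among smooth Fano varieties.
\end{abstract}

\maketitle

\section{Introduction}

In its classical form, the Yau--Tian--Donaldson conjecture predicts that a smooth polarised variety $(X,L)$ carries a constant scalar curvature K\"ahler (cscK) metric in $c_1(L)$ exactly when it is K-polystable \cite{Don02}. By the theorem of Matsushima and Lichnerowicz, a smooth Fano variety with a cscK metric has a reductive automorphism group. So the conjecture predicts that $\Aut(X)$ is reductive as soon as a smooth Fano variety $X$ has one K-polystable polarisation.

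For $L=-K_X$, the conjecture is a theorem \cite{CDS,Tian15}, and Alper, Blum, Halpern-Leistner and Xu gave an algebraic proof of reductivity \cite{ABHLX}. For arbitrary $L$, Abban, Cascini and Cheltsov proved reductivity for smooth Fano threefolds, using their classification \cite{ACC}. We show that the prediction is false in high dimension.

\begin{maintheorem*}
For every sufficiently large $N$, there exist a smooth Fano variety $X$ of dimension $N$ and an ample $\Q$-divisor $L$ on $X$ such that $(X,L)$ is K-polystable and $\Aut(X)$ is not reductive.
\end{maintheorem*}

Here K-polystability refers to all normal test configurations, of all exponents, with no equivariance assumption. We do not know the smallest dimension in which such examples exist.

\begin{corollary*}
In every sufficiently large dimension, there is a K-polystable polarised smooth Fano variety that has no cscK metric in any K\"ahler class.
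\end{corollary*}

Versions of the conjecture with stronger stability conditions are now known \cite{BJ25,DZ,Tru}. For the classical version, Liu \cite{Liu} has announced a counterexample of the type studied in \cite{ACGT}; see also \cite{TZ}. It is a projective bundle over a product of curves of large genus, so it is not Fano, and its obstruction is an irrational double root of a polynomial. We do not use these results. For earlier work on destabilising varieties with non-reductive automorphism groups by filtrations, see \cite{CD,Ito}.

\subsection*{Structure of the proof}

Our variety $X$ degenerates to a smooth variety $X_0$, on which $L$ is nef and big but not semiample. This degeneration has zero Futaki invariant, but it is not a test configuration of $(X,L)$, because its graded ring is not finitely generated. We show that nothing else can violate K-polystability.

\medskip\noindent
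\textbf{(1) Construction.}
In Section~\ref{s:bundles}, we use a non-torsion point of an elliptic curve to construct a degeneration of a Fano projective bundle $Z$ to a cscK manifold $Z_0$ with a non-semiample nef divisor. In Section~\ref{s:futaki}, we define $X$ and $X_0$, and choose a rational class $L$ with vanishing Futaki invariant. Table~\ref{table} lists the varieties involved.

\medskip\noindent
\textbf{(2) Semistability via Chow weights.}
As in \cite{CS}, we specialise a test configuration to a torus-invariant filtration, here on $X_0$. The large scalar curvature of the fibres of $X_0$ compensates for the degeneracy of $L$. In Section~\ref{s:semi}, we deduce that $\DF\geqslant0$, and that $\DF=0$ only if the specialised filtration is asymptotically linear.

\medskip\noindent
\textbf{(3) Polystability via the $\beta$-invariant.}
In Section~\ref{s:poly}, we show that a test configuration with $\DF=0$ comes from a valuation. The $\beta$-invariant determines its log discrepancy, and a vanishing theorem then determines the valuation.

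\begin{table}[ht]
\caption{The varieties used in the proof}\label{table}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Variety} & \textbf{Description} & \textbf{Section}\\
\hline\hline
$V$, $V'$ & Fermat cubic hypersurfaces & \S~\ref{ss:curve}, \S~\ref{ss:extension}\\
\hline
$F$ & divisor of degree $(1,2,2,2,2,2)$ in $\PP^{5\dim V}\times V^5$ & \S~\ref{ss:F}\\
\hline
$Z$, $Z_0$ & projective bundles over $B=V\times V\times V'\times F$ & \S~\ref{ss:F}\\
\hline
$X$, $X_0$ & $\PP^{r+1}$-bundles over $Z\times\PP^m$ and $Z_0\times\PP^m$, with $r\gg0$ & \S~\ref{s:futaki}\\
\hline
\end{tabular}
\end{table}

We work over $\C$. Projective bundles parametrise quotients, and we omit pullbacks from the notation.

\section{Vector bundles and auxiliary varieties}\label{s:bundles}

Let $B$ be a smooth Fano variety with $\Aut^0(B)=1$, let $H_B$ be an ample $\Q$-divisor on $B$, and let
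\begin{equation}\label{e:ext}
0\to A_1\to\cG\to A_2\to0
\end{equation}
be an exact sequence of vector bundles. Let $A_3$ be a second copy of $A_2$. Set
$$
\cE=\cG\oplus A_3,\qquad \cE_0=A_1\oplus A_2\oplus A_3,\qquad Z=\PP(\cE),\qquad Z_0=\PP(\cE_0).
$$
We identify the Picard groups of $Z$ and $Z_0$. Let $\zeta$ be the tautological class, $H=\zeta+H_B$, $n=\dim Z$, and
$$
\Omega(x)=\frac{(H+x\zeta)^n}{n!},\qquad
\bar S(x)=n\frac{-K_Z\cdot(H+x\zeta)^{n-1}}{(H+x\zeta)^n}.
$$

\begin{proposition}\label{p:data}
These data and an integer $a>0$ can be chosen with the following properties.
\begin{enumerate}[\upshape(1)]
\item The bundles $A_1$ and $A_2$ are slope stable with respect to $H_B$, and $\mathrm{ch}(A_1)=\mathrm{ch}(A_2)$.
\item The bundle $\cG$ is globally generated, $A_1$ is not nef, and $-K_Z-\zeta$ is ample on $Z$.
\item The restriction of $H+a\zeta$ to $\PP(A_1)\subset Z_0$ is nef and big, but not semiample.
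\item On $Z_0$, the class $H$ contains a cscK metric.
\item There is a function $\sigma$, strictly increasing on $[0,a]$, with $\sigma\Omega\in\Q[x]$ and the following property. For every small $e\in\Q$, there is a $\Q$-divisor $H_B(e)$, tending to $H_B$ as $e\to0$, such that replacing $H_B$ by $H_B(e)$ preserves {\upshape(1)--(3)}, multiplies $\Omega$ by a constant, and adds $e\sigma$ to $\bar S$.
\end{enumerate}
\end{proposition}

We first record some consequences. By (2), we have $A_1\not\simeq A_2$, and \eqref{e:ext} does not split. The class $H+x\zeta$ is ample on $Z$ for $x\geqslant0$. On $Z_0$, it is ample for $0\leqslant x<a$ and nef for $x=a$.

By (1) and (2), we have $\Aut^0(Z_0)=(\Gm\times\mathrm{GL}_2)/\Gm$. Let $T=\Gm^3/\Gm$ be its maximal torus. We identify its space of real one-parameter subgroups with
$$
\mathfrak t=\{\tau\in\R^3:\tau_1+\tau_2+\tau_3=0\},
$$
where $\tau$ acts on $S^{d_1}A_1\otimes S^{d_2}A_2\otimes S^{d_3}A_3$ with weight $\sum\tau_id_i$. The Chern character of this bundle is symmetric in $d_1,d_2,d_3$. Hence
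\begin{equation}\label{e:trace}
\text{every $\tau\in\mathfrak t$ has total weight zero on $\chi(Z_0,M)$, for every $M\in\Pic(Z_0)$.}
\end{equation}
In particular, the Futaki character vanishes on the whole ample cone of $Z_0$.

We use two existence results. Fermat cubic hypersurfaces of dimension at least two are K\"ahler--Einstein \cite{Tian00}. Also, let $Y$ be a projective manifold with $\Aut^0(Y)=1$ and a cscK metric in an ample class $\Theta$, and let $A$ be a $\Theta$-polystable bundle. Then $\PP(A)$ has an extremal metric in the class $\cO(1)+l\Theta$ for $l\gg0$ \cite[Theorem~1.3]{DS}. This metric is cscK if the Futaki character vanishes.

\begin{lemma}\label{l:stable}
Let $(Y,\Theta)$ be a smooth polarised variety, and let $V$ be a smooth cubic of dimension $\nu\geqslant3$ with hyperplane class $h$. Let $D$ be a divisor and $C$ a bundle of rank $q>2\nu+3$ on $Y$. Suppose that
$$
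0\to\cO(-D-2h)\to C\to A\to0
$$
is an exact sequence of bundles on $Y\times V$, whose first map is given on a general fibre $\{y\}\times V$ by $q$ linearly independent quadrics. Then $A$ is slope stable with respect to $\Theta+ch$ for small $c>0$.
\end{lemma}

\begin{proof}
On a general fibre, $A$ is globally generated, has slope $2/(q-1)$, and has no non-zero map to $\cO_V$. Let $A'$ be a torsion-free quotient of rank $q'$, with $0<q'<q-1$, and write $c_1(A')=dh$. Then $d\geqslant1$, since otherwise $q'$ general sections would trivialise its double dual. If $d=1$, then $q'+1$ general sections generate $A'$ in codimension one, with kernel $\cO_V(-1)$. The resulting $q'+1$ linear forms are independent, because $\Hom(A',\cO_V)=0$. So $q'\leqslant\nu+1$. In all cases $d/q'>2/(q-1)$, so $A$ is stable on a general fibre.

The numbers $c_1(\mathcal S)\cdot\Theta^{\dim Y-1}\cdot h^\nu$ are bounded above over all subsheaves $\mathcal S\subset A$. For small $c$, the degree on the fibres therefore dominates the slope inequality.
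\end{proof}

\subsection{An elliptic curve}\label{ss:curve}

Let $V$ be the Fermat cubic of dimension $\nu\gg0$, and let $\Gamma\subset V$ be the Fermat plane cubic. Embed $\Gamma$ in $V\times V$ as the graph of a translation of infinite order. Then $\cO(1,-1)|_\Gamma$ has degree zero and is not torsion. Choose $d\geqslant3$ such that $\mathcal I_\Gamma(d-2,d-2)$ is globally generated. We can choose $d$ independently of $\nu$, since $\Gamma$ is a fixed curve in a product of two planes.

Set $\cP=\cO(d,d)$. Let $U\subset H^0(\cP)$ be spanned by $H^0(\mathcal I_\Gamma\otimes\cP)$ and two general sections. Then $U$ has no base points. Set
$$
C=\ker(U\otimes\cO\to\cP),\qquad \Theta=\cO(d+\varepsilon,d-\varepsilon),
$$
where $\varepsilon>0$ is small and rational.

\begin{lemma}\label{l:curve}
The class $\cO(1)+\Theta$ on $\PP(C)$ is nef. Its augmented base locus is a curve $\widetilde\Gamma\simeq\Gamma$, on which it has degree zero and is not torsion.
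\end{lemma}

\begin{proof}
The system $U$ defines a map $\phi\colon V\times V\to\PP(U)$. A point of $\PP(C)$ is a point $y$ together with a line through $\phi(y)$. The Koszul surjection $\Lambda^2U\otimes\cO\to C\otimes\cP$ defines the morphism that forgets $y$.

A contracted curve projects onto a curve $\Gamma'$ with $\dim U|_{\Gamma'}\leqslant2$. If $\Gamma'\ne\Gamma$, choose a section $s$ of $\mathcal I_\Gamma(d-2,d-2)$ that is non-zero on $\Gamma'$. Then $s\cdot H^0(\cO(2,2))\subset U$ restricts to a space of dimension at least $3$, a contradiction. So the only contracted curve is the curve $\widetilde\Gamma$ given by the quotient $C|_\Gamma\to\cP^{-1}|_\Gamma$.

Thus $\cO(1)+\cP$ has augmented base locus $\widetilde\Gamma$. The augmented base locus of every nearby class is contained in $\widetilde\Gamma$. Since $\cO(1)+\Theta$ restricts to $\varepsilon\,\cO(1,-1)|_\Gamma$ on this curve, the lemma follows.
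\end{proof}

\subsection{Stable bundles}\label{ss:extension}

Set
$$
C_1=C\oplus\cP^{\oplus2},\qquad C_2=(U\otimes\cO)\oplus\cP,\qquad \widehat C=C_2^{\oplus2}.
$$
Then $C_1$ and $C_2$ have the same Chern character, and their rank is $q=\dim U+1\geqslant\nu^2$. Adding split sequences to the sequence defining $C$, we obtain $0\to C_1\to\widehat C\to C_2\to0$.

Let $V'$ be the Fermat cubic of dimension $\nu'=\lfloor q/3\rfloor$, with hyperplane class $h'$. For large $\nu$,
$$
\max(2\nu+\nu',\,2\nu'+3)<q\leqslant h^0(V',2h').
$$
On $B'=V\times V\times V'$, set $D=\cP+2h'$. The bundles $C_1(D)$ and $\widehat C(D)$ are globally generated. A general section of each gives an exact sequence of bundles $0\to A_1'\to\cG'\to A_2'\to0$, where
$$
A_i'=C_i/\cO(-D),\qquad \cG'=\widehat C/\cO(-D)^{\oplus2}.
$$
The bundle $\cG'$ is globally generated, $\mathrm{ch}(A_1')=\mathrm{ch}(A_2')$, and $\det A_i'=\cO(2d,2d,2)$. In particular, $-K_{B'}-3\det A_1'$ is ample for large $\nu$. By Lemma~\ref{l:stable}, both $A_i'$ are stable with respect to $\Theta'=\Theta+ch'$ for a small rational $c>0$.

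The variety $\PP(A_1')$ is a divisor in $\PP(C_1)\times V'$. Its equation restricts on $\widetilde\Gamma\times V'$ to a quadric on $V'$, so it contains a curve $\widetilde\Gamma\times\{y\}$. Hence $A_1'$ is not nef. By Lemma~\ref{l:curve}, the class $\cO(1)+\Theta'$ on $\PP(A_1')$ is nef and not semiample. It is big, because its augmented base locus on $\PP(C_1)\times V'$ lies over $\Gamma\times V'$.

The class $\Theta'$ is cscK. By \cite{DS} and the argument for \eqref{e:trace}, we may fix an integer $a\gg0$ such that $\cO(1)+(a+1)\Theta'$ is a cscK class on $\PP(A_1'\oplus A_2'\oplus A_2')$.

\subsection{A rational parameter}\label{ss:F}

We need one more factor to obtain property (5). Let $F\subset\PP^{5\nu}\times V^5$ be a general divisor of degree $(1,2,2,2,2,2)$, and let $h_0,\ldots,h_5$ be the hyperplane classes. Then
$$
-K_F=5\nu h_0+(\nu-3)(h_1+\cdots+h_5),
$$
and $F$ is the projectivisation of the bundle $\cO^{\oplus(5\nu+1)}/\cO(-2,\ldots,-2)$ on $V^5$. By Lemma~\ref{l:stable} and \cite{DS}, we have $\Aut^0(F)=1$, and $F$ has a cscK class
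$$
H_F=2h_0+\sum_{i=1}^5\frac{h_i}{t_i},
$$
where the $t_i$ are positive rational numbers, not all equal.

\begin{proof}[Proof of Proposition~\ref{p:data}]
Set
$$
B=B'\times F,\qquad A_i=A_i'(h_0),\qquad \cG=\cG'(h_0),\qquad H_B=(a+1)\Theta'+H_F-h_0.
$$
Then $Z$ and $Z_0$ are products of $F$ with projective bundles over $B'$. The divisor $-K_F-h_0$ is ample, and stability is preserved by pullback to a polarised product. So (1)--(4) follow from \S~\ref{ss:extension}.

For (5), write $y=2+x$, $s_1=\sum t_i$ and $s_2=\sum t_i^2$. Up to a common factor independent of $x$, we have
\begin{align*}
\int_F\exp(H_F+xh_0)&=y^{5\nu-1}(5\nu+2\nu s_1y),\\
\int_F(-K_F)\exp(H_F+xh_0)&=(\text{a function of $y$ and $s_1$})-2\nu(\nu-3)s_2\,y^{5\nu}.
\end{align*}
Take $\sigma=y/(5\nu+2\nu s_1y)$. It suffices to move $t\in\Q^5$ slightly so that $s_1$ is unchanged and $s_2$ decreases by $e/(2\nu(\nu-3))$. On the hyperplane $s_1=0$, the form $s_2$ is positive definite of rank four. By the Hasse--Minkowski theorem, it represents every positive rational number. A sphere with a rational point has dense rational points, so the required $t$ exists.
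\end{proof}

\section{The degeneration and its Futaki invariant}\label{s:futaki}

Fix the data of Proposition~\ref{p:data}. Let $r\gg0$, let $m\in\{r+1,r+2\}$, and let $h$ be the hyperplane class of $\PP^m$. Set
$$
X=\PP_{Z\times\PP^m}\big(\cO^{\oplus(r+1)}\oplus\cO(\zeta-h)\big),
$$
and define $X_0$ in the same way from $Z_0$. Their dimension $N=n+m+r+1$ takes all sufficiently large values. Let $\xi$ be the tautological class. For a rational number $b>a$, set
$$
L=a\xi+H+bh.
$$
Then $L$ is ample on $X$, and nef and big on $X_0$. It is not semiample on $X_0$, since it restricts to $H+a\zeta+(b-a)h$ on the section given by $\cO(\zeta-h)$.

\begin{lemma}\label{l:fano}
The variety $X$ is Fano, and $\Aut(X)$ is not reductive.
\end{lemma}

\begin{proof}
We have $-K_X=(r+2)\xi-K_Z-\zeta+(m+2)h$. This is ample, because both $-K_Z-\zeta+(m+2)h$ and $-K_Z+(r+1)\zeta+(m-r)h$ are ample on $Z\times\PP^m$.

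Since \eqref{e:ext} is a non-split extension of non-isomorphic stable bundles of equal slope, $\cG$ is simple, $\Hom(A_3,\cG)=0$ and $\Hom(\cG,A_3)=\C$. Thus
$$
\Aut^0(Z)=\Aut(\cE)/\Gm\simeq\mathbb G_a\rtimes\Gm.
$$
Blanchard's lemma gives a homomorphism $\Aut^0(X)\to\Aut^0(Z)$. It is surjective, since $\Aut^0(Z)$ preserves the isomorphism class of $\cO(\zeta)$.
\end{proof}

\subsection{Leading terms}\label{ss:leading}

Let $y_0,\ldots,y_m$ be coordinates on $\PP^m$. Let $z_0,\ldots,z_r,u$ be the fibre coordinates of $X$ and $X_0$. We call
$$
A_1,\ A_2,\ A_3,\quad u,\quad z_0,\ldots,z_r,\quad y_0,\ldots,y_m
$$
the \emph{blocks}. The four groups of blocks have classes $\zeta$, $\xi-\zeta+h$, $\xi$ and $h$, respectively. The space of sections of a line bundle on $X_0$ is a direct sum of spaces
$$
H^0\big(B,\theta\otimes S^{d_1}A_1\otimes S^{d_2}A_2\otimes S^{d_3}A_3\big)\,u^jz^{\alpha'}y^{\alpha''}.
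$$
We call their elements \emph{homogeneous}, of \emph{multidegree} $(\theta,d_1,d_2,d_3,j,\alpha',\alpha'')$. Multidegrees lie in a lattice $\Lambda$, which has a class map $\Lambda\to\Pic(X)=\Pic(X_0)$.

Fix a lexicographic order on $\Lambda$ in which the block $A_2$ is larger than $A_1$. The direct image on $B$ of a line bundle on $X$ is filtered by multidegrees, using \eqref{e:ext}. So every non-zero section $s$ on $X$ has a non-zero homogeneous leading term $\ini(s)$ on $X_0$. This operation is multiplicative, and the leading terms of a linear system span a space of the same dimension.

An integral linear function $\varpi$ of the block degrees, with $\varpi(A_1)<\varpi(A_2)$, defines a smooth $\Gm$-equivariant degeneration $\cX_\varpi\to\mathbb A^1$ of $X$ to $X_0$. Given finitely many classes, we can choose $\varpi$ to be strictly increasing on the multidegrees of each. For those classes, $\ini(s)$ is the limit of $s$ in $\cX_\varpi$.

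From now on, $k$ is sufficiently divisible. Set $R_k=H^0(X,kL)$, $Q_k=\ini(R_k)$, $R=\bigoplus R_k$ and $Q=\bigoplus Q_k$. Consider the smooth polytope
$$
P=\Big\{p=(x,p',p'')\in\R_{\geqslant0}\times\R_{\geqslant0}^{r+1}\times\R_{\geqslant0}^{m+1}:\ \sum p_i'=a-x,\ \sum p_i''=b-x\Big\}.
$$
Integrals over $P$ and its facets are taken with lattice measures. We have $Q_k=\bigoplus Q_{k,\alpha}$, where $\alpha=(j,\alpha',\alpha'')$ runs over the lattice points of $kP$, and $Q_{k,\alpha}\subset H^0(Z_0,kH+j\zeta)$. Kodaira vanishing on $Z$ gives
\begin{equation}\label{e:RR}
\dim Q_{k,\alpha}=\chi(kH+j\zeta)=k^n\Omega(j/k)\Big(1+\frac{\bar S(j/k)}{2k}\Big)+O(k^{n-2}).
\end{equation}
Since $kH+j\zeta=(k-j/a)H+(j/a)(H+a\zeta)$, Kodaira vanishing on $Z_0$ gives a constant $j_0$ such that
\begin{equation}\label{e:full}
Q_{k,\alpha}=H^0(Z_0,kH+j\zeta)\quad\text{for }j\leqslant ka-j_0.
\end{equation}

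\subsection{The polarisation}

Set $\rho(x)=\Omega(x)(a-x)^r(b-x)^m$ and
$$
W(x)=\Big(\bar S(x)+\frac{r(r+1)}{a-x}+\frac{m(m+1)}{b-x}-\bar s\Big)\rho(x),
$$
where the constant $\bar s$ is determined by $\rho(0)+\int_0^aW=0$. Write $W=W_+-W_-$ for the positive and negative parts.

\begin{lemma}\label{l:balance}
For every large $r$, there are rational numbers $b>a$ and $e$, with $e\to0$ as $r\to\infty$, such that the following hold after replacing $H_B$ by $H_B(e)$.
\begin{enumerate}[\upshape(1)]
\item $\int_0^axW\,dx=0$.
\item There is $x_*=O(1/r)$ such that $W<0$ on $[0,x_*)$ and $W>0$ on $(x_*,a)$.
\item $W_-\leqslant Cr\rho$ and $\int x^3W_+\leqslant Cr^{-2}\int xW_+$.
\item For fixed $x_0\in(0,a)$ and large $r$, we have $W\geqslant cr^2\rho/(a-x)$ on $[x_0,a)$.
\end{enumerate}
The constants $C,c>0$ do not depend on $r$.
\end{lemma}

\begin{proof}
Set $\lambda_0=\Omega'(0)/\Omega(0)>0$ and $b=m/\lambda$, where $\lambda\in[\lambda_0/2,2\lambda_0]$. All estimates below are uniform in $\lambda$ and in small $e$. The functions
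$$
\vartheta=\log\Omega+m\log(1-x/b),\qquad \sigma_0=\bar S+\frac{m(m+1)x}{b(b-x)}
$$
are bounded in $C^3[0,a]$ as $r\to\infty$, and $\rho$ is proportional to $(a-x)^r\exp\vartheta$. Write $\langle\cdot\rangle$ and $\mathrm{Cov}$ for mean and covariance with respect to $\rho\,dx$. The variable $y=rx/a$ converges, with all its moments, to the exponential distribution of mean one.

Let $\Phi=x(a-x)\rho/a$. Then $\rho(0)+\int\Phi''=0$ and $\int x\Phi''=0$. Differentiating, we get
$$
\frac{\Phi''}{\rho}=\sigma_1+2\vartheta'\Big(1-\frac{(r+2)x}{a}\Big)+\frac{x(a-x)}{a}\big(\vartheta''+\vartheta'^2\big),
$$
where
$$
\sigma_1=\frac{r(r+1)}{a-x}-\frac{(r+1)(r+2)}{a}=\frac{(r+1)\big((r+2)x-2a\big)}{a(a-x)}.
$$
Set $\chi=\sigma_1+\sigma_0-\Phi''/\rho$. Then $\chi(0)=O(1)$ and $\chi=\chi(0)+2\vartheta'(0)y+O((y+y^2)/r)$. The definition of $\bar s$ gives
\begin{equation}\label{e:W}
W/\rho=\Phi''/\rho+\chi-\langle\chi\rangle=\sigma_1+\sigma_0-\langle\chi\rangle.
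\end{equation}
For $e=0$, it follows that
$$
\frac ra\cdot\frac{\int xW}{\int\rho}=\mathrm{Cov}(y,\chi)\longrightarrow2(\lambda_0-\lambda).
$$
So, for large $r$, the integral $\int xW$ vanishes for some real $\lambda$.

Choose a rational $\lambda$ close to this value. Passing to $H_B(e)$ adds $e\,\mathrm{Cov}(x,\sigma)$ to $\int xW/\int\rho$. Both this quotient and $\mathrm{Cov}(x,\sigma)$ are rational, and the latter is positive. Thus (1) holds for a rational $e$, which we can make arbitrarily small.

By \eqref{e:W}, the function $W/\rho$ equals $\sigma_1+O(1)$, and it is strictly increasing for large $r$. This gives (2), (4) and the first part of (3). The second part follows from
$$
\frac{\int x^iW_+}{\int\rho}\sim\Big(\frac ar\Big)^{i-1}\int_2^\infty y^i(y-2)\exp(-y)\,dy.\qedhere
$$
\end{proof}

From now on, $H$ and $L$ are chosen as in Lemma~\ref{l:balance}. The next lemma says that the Futaki character of $(X_0,L)$ vanishes.

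\begin{lemma}\label{l:futaki}
Let $\psi$ be a linear function on $\Lambda_\R$. Its mean over a homogeneous basis of $Q_k$ is $ck+o(1)$ for a constant $c$. The same holds for its mean on $\chi(X_0,kL)$.
\end{lemma}

\begin{proof}
On multidegrees of class $kL$, the function $\psi$ is the sum of some $\tau\in\mathfrak t$ and a function $k\ell(\alpha/k)$, with $\ell$ affine. By symmetry in the $z_i$ and in the $y_i$, we may assume that $\ell$ depends only on $x$. By \eqref{e:RR} and the Euler--Maclaurin formula, the constant term of its mean is proportional to $\ell(0)\rho(0)+\int\ell W=0$.

By \eqref{e:trace}, the total weight of $\tau$ on $\chi(X_0,kL)$ is zero. By \eqref{e:full}, only $O(k^m)$ values of $\alpha$ contribute to its total weight on $Q_k$, which is therefore $O(k^{m+n+1})=o(k^N)$.
\end{proof}

\section{Semistability via Chow weights}\label{s:semi}

Let $(\cX,\mathcal L)$ be a normal ample test configuration of $(X,L)$. It corresponds to a finitely generated decreasing $\mathbb Z$-filtration $\cF$ of $R$, with $\cX_0=\mathrm{Proj}(\gr_\cF R)$; see \cite{BHJ}. Write $\cF(s)=\max\{\lambda:s\in\cF^\lambda R_k\}$. After a shift, we may assume that $\cF\geqslant0$. We normalise the Donaldson--Futaki invariant so that the mean jumping number on $R_k$ is
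\begin{equation}\label{e:DF}
ck-\tfrac12\DF(\cX,\mathcal L)+O(1/k).
\end{equation}
Setting $\cF^\lambda Q=\ini(\cF^\lambda R)$ gives a multiplicative filtration of $Q$ by homogeneous subspaces, with the same jumping numbers. It need not be finitely generated. We study it through Chow weights and Okounkov bodies, as in \cite{Sz}.

\subsection{Okounkov bodies}

Choose a $T$-invariant flag valuation on $Z_0$, using eigencoordinates at a fixed point. It gives an Okounkov body $\Delta\subset P\times\R^n$ of $Q$, on which the multidegree divided by $k$ is an affine function. In particular, every $\tau\in\mathfrak t$ is an affine function on $\Delta$. Let $G\geqslant0$ be the upper semicontinuous concave transform of $\cF$. Twisting $\cF$ by $\tau$, that is, adding the $\tau$-weights to the jumping numbers, replaces $G$ by $G+\tau$.

Over a rational interior point $p\in P$, the slice $\Delta_p$ and the restriction of $G$ are the Okounkov body and concave transform of $\bigoplus_kQ_{k,kp}$. The same holds for slices by multidegree \cite{LM,BC}. In particular, $\vol(\Delta_p)=\Omega(x)$, and $\tau$ has mean zero on $\Delta_p$ by \eqref{e:trace}. Set
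$$
f(p)=\frac1{\Omega(x)}\int_{\Delta_p}G,\qquad g_\tau(p)=\max_{\Delta_p}(G+\tau),\qquad J_\tau=g_\tau-f,\qquad J=\inf_{\tau\in\mathfrak t}J_\tau\geqslant0.
$$
The functions $g_\tau$ and $(\Omega f)^{1/(n+1)}$ are concave, the latter by the Brunn--Minkowski inequality. They are upper semicontinuous on a polytope, hence continuous. For fixed $x$, the slice does not depend on $(p',p'')$, so $f$ is concave in these variables. For interior $p$, the convex function $\tau\mapsto g_\tau(p)$ is proper, so the infimum is attained.

Let $\lambda_i$ be the jumping numbers on $Q_{k,\alpha}$ divided by $k$, and let $\bar\lambda_{k,\alpha}$ be their mean. Set
$$
c_{k,\alpha}=k\big(f(\alpha/k)-\bar\lambda_{k,\alpha}\big).
$$
The $\lambda_i$ are bounded above by the values of $G$ at distinct points of $\Delta_{\alpha/k}\cap\frac1k\mathbb Z^n$. A convex subset of a fixed box contains $k^n\vol+O(k^{n-1})$ points of $\frac1k\mathbb Z^n$. Applying this to the superlevel sets of $G$ and using \eqref{e:RR}, we see that
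\begin{equation}\label{e:crude}
c_{k,\alpha}\text{ is bounded below, uniformly in $k$ and $\alpha$.}
\end{equation}

\begin{lemma}\label{l:EM}
With $\Phi=\Omega f$ and $d=\dim P$, we have
$$
\sum_{\alpha\in kP}\Phi(\alpha/k)=k^d\int_P\Phi+\frac{k^{d-1}}2\int_{\partial P}\Phi+o(k^{d-1}).
$$
\end{lemma}

\begin{proof}
Multiplying $\Phi$ by a partition of unity, we may replace $P$ by an orthant. Consider the restrictions $g$ to half-lines parallel to the axes. They are absolutely continuous. Their derivatives form a relatively compact subset of $L^1$, because uniform convergence of continuous concave functions on an interval implies $L^1$ convergence of their derivatives. Hence
$$
\sum_{i\geqslant0}g(i/k)-\frac{g(0)}2-k\int_0^\infty g=\int_0^\infty g'(t)\Big(\{kt\}-\frac12\Big)dt
$$
tends to zero uniformly in $g$. Apply this to each coordinate in turn.
\end{proof}

\subsection{Three estimates}

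The constants in the next proposition depend only on the data of Proposition~\ref{p:data}. In particular, they are independent of $r$, of the small parameter $e$, and of $\cF$.

\begin{proposition}\label{p:estimates}
There are $x_0\in(0,a)$ and $\delta,C>0$ with the following properties. Let $p$ be an interior point of $P$ with first coordinate $x$, and let $k\to\infty$ with $\alpha/k\to p$.
\begin{enumerate}[\upshape(1)]
\item We have $\liminf c_{k,\alpha}\geqslant-CJ(p)/(a-x)$.
\item Suppose that $p=(1-t)p_-+tp_+$, where $t\in[0,1]$ and the points $p_\pm\in P$ have first coordinates at most $x'\leqslant x_0$. Then, for every $\tau\in\mathfrak t$,
$$
f(p)\geqslant(1-t)f(p_-)+tf(p_+)-Cx'^2\big((1-t)J_\tau(p_-)+tJ_\tau(p_+)\big).
$$
\item If $x<x_0$, then $\liminf c_{k,\alpha}\geqslant\delta J(p)$.
\end{enumerate}
\end{proposition}

The proof uses Donaldson's convexity argument \cite{Don05}; for its twisted form, compare \cite{Der}. We write $\MA$ for the Monge--Amp\`ere probability measure and $\bE$ for the Monge--Amp\`ere energy, so that $\bE'=\MA$.

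Equip $kH+j\zeta$ with a metric of curvature $k\omega$, where $\omega$ lies in a $C^\infty$-compact set of K\"ahler forms on $Z_0$. Let $\mu$ be the normalised volume form of $\omega$, and let $s_1,\ldots,s_d$ be an $L^2(\mu)$-orthonormal basis of sections. The Bergman kernel expansion reads
\begin{equation}\label{e:bergman}
\frac1d\sum|s_i|^2=1+\frac{S(\omega)-\bar S}{2k}+O(k^{-2})\quad\text{in }C^2,
\end{equation}
where $S(\omega)$ is the scalar curvature. It is uniform in $\omega$. Indeed, its proof in \cite{BBS} uses only local potentials of $k\omega$ and H\"ormander's estimate, so the line bundles need not be powers of a single one; see also \cite{CLMM}.

Let $\alpha/k$ lie in a compact subset of the interior of $P$. By \eqref{e:full}, we can choose the basis to be adapted to the filtration of $Q_{k,\alpha}$. Define the \emph{Bergman ray}
$$
\varphi^{k,\alpha}_t=\frac1k\log\Big(\frac1d\sum e^{kt\lambda_i}|s_i|^2\Big),\qquad t\geqslant0.
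$$
The energy $\bE$ is convex along such rays and their convex combinations. Its slope at infinity along $\varphi_t^{k,\alpha}$ is the asymptotic mean of the filtration generated by $Q_{k,\alpha}$ \cite{Don05}. That filtration is contained in $\cF$, so the slope is at most $f(\alpha/k)$. Comparing this with the slope at zero and using \eqref{e:bergman}, we get
\begin{equation}\label{e:donaldson}
\int\dot\varphi_0\,d\mu=\bar\lambda_{k,\alpha}+O(1/k),\qquad
2c_{k,\alpha}\geqslant-\int\dot\varphi_0\big(S(\omega)-\bar S\big)d\mu+O(1/k).
\end{equation}
We may also twist the filtration by $\tau$. By \eqref{e:trace}, this changes neither $f$ nor $\bar\lambda_{k,\alpha}$. The twisted ray satisfies $\dot\varphi_0\leqslant g_\tau(\alpha/k)$.

Fix metrics on $H$ and $\zeta$ that are invariant under the compact torus $T_c\subset T$. Choose them so that the curvature $\omega_0$ of $H$ is K\"ahler and the curvature $\eta$ of $\zeta$ is $\omega_0$-harmonic. For small $x_0$, the form $\omega_x=\omega_0+x\eta$ is K\"ahler on $[0,2x_0]$. Since $\eta$ has constant trace, the normalised volume forms satisfy
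\begin{equation}\label{e:mu}
\mu_x=\big(1+O(x^2)\big)\mu_0.
\end{equation}
Suppose that $(k,\alpha)=\sum(k_i,\alpha_i)$, with summands from a fixed finite set. The rays defined by these fixed metrics satisfy
\begin{equation}\label{e:super}
\varphi_t^{k,\alpha}\geqslant\sum\frac{k_i}k\varphi_t^{k_i,\alpha_i}-C',
\end{equation}
where $C'$ is independent of $k$ and $t$. To see this, take a product of basis sections, one for each summand. Its norm is at most $e^{O(k)}$, and its filtration value is at least the sum of the values of its factors. Expand it in the adapted basis and apply the Cauchy--Schwarz inequality.

\begin{proof}[Proof of Proposition~\ref{p:estimates}(1)]
The class $H+a\zeta$ is nef. So $\lambda(H+x\zeta)-K_{Z_0}$ is ample for $\lambda=C_1/(a-x)$, with $C_1$ uniform. The Aubin--Yau theorem gives a K\"ahler form $\omega$ in $H+x\zeta$ with $\mathrm{Ric}(\omega)\geqslant-\lambda\omega$. Thus $S(\omega)-\bar S\geqslant-C_2/(a-x)$.

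Apply \eqref{e:donaldson} to $\omega+(j/k-x)\eta$ and to the filtration twisted by $\tau$. For large $k$, we obtain
$$
2c_{k,\alpha}\geqslant\int\big(g_\tau(\alpha/k)-\dot\varphi_0\big)(S-\bar S)\,d\mu+o(1)
\geqslant-\frac{2C_2}{a-x}\Big(J_\tau(\alpha/k)+\frac{c_{k,\alpha}}k\Big)+o(1).
$$
Let $k\to\infty$ and minimise over $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:estimates}(2)]
By continuity, we may assume that $t$ is rational and that $p_\pm$ are rational interior points. Let $\varphi^\pm$ be the Bergman rays of the $\tau$-twisted filtration on $Q_{k,kp_\pm}$, for the fixed metrics. By \eqref{e:super}, the slope of $\bE$ at infinity along $(1-t)\varphi^-+t\varphi^+$ is at most $f(p)$. Convexity gives
$$
f(p)\geqslant\int\big((1-t)\dot\varphi_0^-+t\dot\varphi_0^+\big)d\mu_x+o(1).
$$
The function $g_\tau(p_\pm)-\dot\varphi_0^\pm$ is non-negative. Its integral against its own volume form tends to $J_\tau(p_\pm)$. By \eqref{e:mu}, its integral against $\mu_x$ is at most $(1+Cx'^2)J_\tau(p_\pm)+o(1)$. This proves the inequality.
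\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:estimates}(3)]
Let $\mathbf M$ be the Mabuchi energy. Let $\mathbf J_T(\varphi)$ be the infimum of $\int\varphi\,d\mu_x-\bE(\varphi)$ over the $T$-orbit of $\varphi$. A cscK metric implies that $\mathbf M$ is coercive modulo $T$ on $T_c$-invariant potentials \cite{AJL}. Coercivity of the relative Mabuchi energy persists in nearby classes, with uniform constants \cite[Theorem~A]{BJT}. By \eqref{e:trace}, the relative energy is $\mathbf M$ itself. So, after shrinking $x_0$, we have
\begin{equation}\label{e:coercive}
\mathbf M\geqslant\delta_1\mathbf J_T-C_1
\end{equation}
on invariant potentials in $H+x\zeta$, uniformly for $x\leqslant x_0$ and small $e$.

\emph{Step 1: a comparison ray.}
Fix $\varepsilon>0$. Choose a small rational simplex around $p$, with vertices $p_i$, and write $p=\sum c_ip_i$ with $c_i>0$. Then choose a large $k_0$, and set
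$$
\Psi_t=\sum c_i\varphi_t^{k_0,k_0p_i},
$$
using bases of $T$-eigenvectors. This is an invariant K\"ahler potential for $\omega_x$. Below, $C'$ denotes constants independent of $t$ and $k$, and $o(1)$ refers to $k\to\infty$ with $t$ fixed.

We can write $(k,\alpha)$ as $\sum n_i(k_0,k_0p_i)$ plus a very ample degree from a finite set, with $n_ik_0/k\to c_i$. Then \eqref{e:super} and the convexity of $\bE$ give
\begin{equation}\label{e:compare}
\varphi_t^{k,\alpha}\geqslant\Psi_t-C'-o(1),\qquad
\bE(\varphi_t^{k,\alpha})\leqslant tf(p)+o(1),\qquad
\bE(\Psi_t)\geqslant t\big(f(p)-\varepsilon\big)-C'.
\end{equation}
For the last inequality, note that \eqref{e:donaldson} makes the slope at zero close to $f(p)$ when the simplex is small and $k_0$ is large. The first two inequalities also give $\bE(\Psi_t)\leqslant tf(p)+C'$.

For $t>0$, acting on $\Psi_t$ by an element of $T$ amounts to twisting the jumping numbers by some $\tau$. This preserves $\bE$, by \eqref{e:trace}. The $\mu_x$-mean of the resulting potential is at least $t\sum c_ig_{\tau,i}-C'$, where $g_{\tau,i}$ is the largest normalised twisted jumping number on $Q_{k_0,k_0p_i}$. Here $C'$ is independent of $\tau$. As $k_0\to\infty$ and the simplex shrinks, the convex function $\tau\mapsto\sum c_ig_{\tau,i}$ converges to the proper function $g_\tau(p)$. So their minima converge, and we may assume that
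\begin{equation}\label{e:JT}
\mathbf J_T(\Psi_t)\geqslant t\big(J(p)-\varepsilon\big)-C'.
\end{equation}

\emph{Step 2: a twisted cscK metric.}
Fix $t$. Set $\chi=\omega_x+dd^c\Psi_t$ and
$$
\mathbf D(\varphi)=\bE(\varphi)-\bE(\Psi_t)-\int(\varphi-\Psi_t)\MA(\varphi).
$$
The derivative of $\mathbf D$ is $(\mathrm{tr}_\varphi\chi-n)\MA(\varphi)$. Up to dimensional constants, $\mathbf D$ is comparable with Aubin's functional $\mathbf I(\varphi,\Psi_t)$. Thus $\mathbf M+\mathbf D$ is a proper twisted Mabuchi energy. By \cite[Theorem~4.1]{CC}, it has a smooth critical point $\varphi'$. The corresponding metric is unique \cite{BB}, so it is $T_c$-invariant.

The functional $\mathbf I$ is invariant under automorphisms and satisfies the triangle inequality up to a dimensional constant \cite[Theorem~1.8]{BBEGZ}. So \eqref{e:coercive} gives
\begin{equation}\label{e:twisted}
\mathbf M(\varphi')+\mathbf D(\varphi')\geqslant2\delta\,\mathbf J_T(\Psi_t)-C',
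\end{equation}
where $\delta>0$ depends only on $\delta_1$ and $n$.

\emph{Step 3: quantisation.}
We now compute $\bE$ and $\mathbf D$ with respect to $\omega_{j/k}$. On fixed smooth potentials, this changes them by $o(1)$. For a Hermitian form $\mathbf h$ on $Q_{k,\alpha}$ with orthonormal basis $s_1,\ldots,s_d$, set
$$
\mathrm{FS}(\mathbf h)=\frac1k\log\Big(\frac1d\sum|s_i|^2\Big),\qquad
\mathbf Z(\mathbf h)=2k\,\bE(\mathrm{FS}(\mathbf h))+\frac2d\log\det\mathbf h.
$$
Let $\mathbf h_t$ be the geodesic of Hermitian forms that defines $\varphi_t^{k,\alpha}$. Let $\mathbf h'$ be the $L^2$-form of $\varphi'$, taken with respect to $\MA(\varphi')$. Then
$$
\mathbf Z(\mathbf h_t)-\mathbf Z(\mathbf h_0)\leqslant2tc_{k,\alpha},\qquad
\mathbf Z(\mathbf h')-\mathbf Z(\mathbf h_0)=\mathbf M(\varphi')+o(1).
$$
The first relation follows from convexity. The second follows by differentiating $\log\det$ along the segment from $0$ to $\varphi'$ and using \eqref{e:bergman}.

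The functional $\mathbf D+n\bE$ is the energy twisted by a K\"ahler form, so it is convex along Bergman geodesics. Hence $\mathbf Z+\mathbf D\circ\mathrm{FS}$ is geodesically convex for $2k\geqslant n$. The geodesic from $\mathbf h'$ to $\mathbf h_t$ has logarithmic eigenvalues $O(k)$. By \eqref{e:bergman} and the equation for $\varphi'$, the initial derivative of $\mathbf Z+\mathbf D\circ\mathrm{FS}$ along it is $o(1)$. Therefore
$$
2tc_{k,\alpha}+\mathbf D(\varphi_t^{k,\alpha})\geqslant\mathbf M(\varphi')+\mathbf D(\varphi')-o(1).
$$
By \eqref{e:compare}, we have $\mathbf D(\varphi_t^{k,\alpha})\leqslant\varepsilon t+C'+o(1)$. Together with \eqref{e:JT} and \eqref{e:twisted}, this yields
$$
2t\liminf c_{k,\alpha}\geqslant2\delta t\big(J(p)-\varepsilon\big)-\varepsilon t-C'.
$$
Let $t\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\subsection{The Donaldson--Futaki invariant}

\begin{proposition}\label{p:semi}
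If $r$ is large, then $\DF(\cX,\mathcal L)\geqslant0$ for every normal test configuration of $(X,L)$. If equality holds, then $G$ is an affine function of the normalised multidegree.
\end{proposition}

\begin{proof}
Let $\gamma(x)=\delta$ for $x<x_0$, and $\gamma(x)=-C/(a-x)$ otherwise. Combine \eqref{e:RR}, \eqref{e:DF} and Lemma~\ref{l:EM}. By \eqref{e:crude}, we can apply Fatou's lemma to the numbers $c_{k,\alpha}$. Then Proposition~\ref{p:estimates} gives
\begin{equation}\label{e:main}
\DF\cdot\int_P\Omega\geqslant-\int_{\partial P}f\Omega-\int_Pf(\bar S-\bar s)\Omega+2\int_P\gamma J\Omega.
\end{equation}

The mean of a concave function over the boundary of a standard simplex is at most its mean over the simplex, with equality only for affine functions. Indeed, integrate along rays from the barycentre, and use that the value at the barycentre is at least the mean. Apply this to both simplex factors of each slice $x=\mathrm{const}$ of $P$. Their ratios of boundary measure to volume are $r(r+1)/(a-x)$ and $m(m+1)/(b-x)$. So the right-hand side of \eqref{e:main} is at least the integral, over $(q',q'')$ in the product of the standard simplices, of
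\begin{equation}\label{e:segment}
-f(0)\rho(0)-\int_0^afW+2\int_0^a\gamma J\rho.
\end{equation}
Here $f$ and $J$ are restricted to the segment $x\mapsto(x,(a-x)q',(b-x)q'')$.

Fix such a segment, with $(q',q'')$ interior. For $0<x_1<x<a$, set $t=x_1/x$ and
$$
D(x_1,x)=f(x_1)-(1-t)f(0)-tf(x).
$$
Choose $\tau$ with $J_\tau(x_1)=J(x_1)$. Concavity of $g_\tau$ gives
\begin{equation}\label{e:concave}
D+J(x_1)\geqslant(1-t)J_\tau(0)+tJ_\tau(x)\geqslant tJ(x).
\end{equation}
If $x\leqslant x_0$, then Proposition~\ref{p:estimates}(2) and \eqref{e:concave} give $D\geqslant-Cx^2(D+J(x_1))$, so $D\geqslant-Cx^2J(x_1)$. For $x>x_0$, we use \eqref{e:concave} directly. With $C_1=\max(C,x_0^{-2})$, we obtain in both cases
\begin{equation}\label{e:three}
D(x_1,x)\geqslant-C_1x^2J(x_1)+\mathbf 1_{x>x_0}\,\frac{x_1}xJ(x).
\end{equation}

For large $r$, we have $x_*<x_0$. Set $I=\int xW_+=\int xW_-$. Since $\int W_--\int W_+=\rho(0)$, we have
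\begin{equation}\label{e:identity}
-f(0)\rho(0)-\int_0^afW=\frac1I\int_0^{x_*}\!\!\int_{x_*}^aD(x_1,x)\,xW_+(x)W_-(x_1)\,dx\,dx_1.
\end{equation}
By \eqref{e:three} and Lemma~\ref{l:balance}, the expression \eqref{e:segment} is therefore at least
$$
\Big(2\delta-\frac{C_2}r\Big)\int_0^{x_0}J\rho+\big(cr^2-2C\big)\int_{x_0}^a\frac{J\rho}{a-x}.
$$
The constants do not depend on $r$ or $\cF$. For large $r$, both coefficients are positive, so $\DF\geqslant0$.

Suppose that $\DF=0$. Then $J=0$ almost everywhere, and $f$ is affine in $p'$ and in $p''$ separately. By \eqref{e:three} and \eqref{e:identity}, it is also affine along each of the segments above.

Choose an interior point $p$ and $\tau\in\mathfrak t$ with $J_\tau(p)=0$, so that $G+\tau$ is constant on $\Delta_p$. Let $\ell\geqslant G+\tau$ be a supporting affine function at an interior point of $\Delta_p$. It is constant on $\Delta_p$, so it is pulled back from $P$. Averaging over slices gives $\ell\geqslant f$, with equality at $p$. Equality spreads along the three families of directions in which $f$ is affine, so $\ell=f$ on $P$. Hence $G=\ell-\tau$.
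\end{proof}

\section{Polystability via the $\beta$-invariant}\label{s:poly}

Fix a large $r$, and suppose that $\DF(\cX,\mathcal L)=0$. By Proposition~\ref{p:semi}, the function $G$ comes from a linear function $\psi$ on the multidegrees whose class is proportional to $L$. For a homogeneous section $s_0$, write $\psi(s_0)$ for its value on the multidegree. Then
\begin{equation}\label{e:defect}
\cF(s)\leqslant\psi(\ini s)\quad\text{for all non-zero }s\in R_k.
\end{equation}
We call the difference the \emph{defect} of $s$. Our aim is to find enough sections of defect zero to identify $\cF$.

\subsection{The valuation}

\begin{lemma}\label{l:integral}
The central fibre $\cX_0$ is integral.
\end{lemma}

\begin{proof}
Choose a basis of $R_k$ adapted both to $\cF$ and to the filtration by multidegrees. By \eqref{e:DF} and Lemma~\ref{l:futaki}, its mean defect tends to zero. So all but $o(k^N)$ of its elements have defect less than $1/2$.

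The scheme $\cX_0$ has pure dimension $N$ and no embedded components. Thus, for large $k$, every non-zero bihomogeneous ideal of $\gr_\cF R$ has dimension at least $ck^N$ in degree $k$, for some $c>0$. It therefore contains a non-zero bihomogeneous combination of the images of those basis elements. This combination is the image of a section of defect less than $1/2$.

If two such ideals had zero product, we would get sections $s,s'$ of defect less than $1/2$ with $\cF(ss')\geqslant\cF(s)+\cF(s')+1$. This contradicts \eqref{e:defect}. So $\gr_\cF R$ is a domain.
\end{proof}

After a shift, $\cF$ is therefore given by an integer-valued valuation $v$ on $X$, which is trivial or divisorial \cite{BHJ}. If $v$ is trivial, so is the test configuration. Assume that $v$ is divisorial.

Since $L$ is ample, we now have $\min G=0$. Let $\Pi\subset\Lambda_\R$ be the polytope of multidegrees of class $L$ with non-negative block degrees. Choose a vertex of $\Pi$ at which $\psi=0$. It involves exactly three blocks: one $A_i$, one $y_j$, and one of $u,z_0,\ldots,z_r$. The classes of these blocks, together with $\Pic(B)$, freely generate $\Pic(X)$. So $\psi$ extends uniquely to a linear function on $\Lambda_\R$ that vanishes on $\Pic(B)$ and on these three blocks. This extension is non-negative on all blocks.

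\begin{lemma}\label{l:all}
We have $v(s)\leqslant\psi(\ini s)$ for every non-zero section $s$ of every line bundle $M$ on $X$. In particular, $v$ is trivial on $\C(B)$.
\end{lemma}

\begin{proof}
It suffices to find a section $s'$ of $kL-M$ whose leading term involves only the three chosen blocks, and then to apply \eqref{e:defect} to $ss'$. For this, we need a section of $S^d\cE\otimes\theta$ with leading term in $S^dA_i\otimes\theta$. Here $\theta=kH_B+O(1)$ and $d=k(1+x)+O(1)$, with $x\in\{0,a\}$. If $i=2$ or $i=3$, it exists for large $k$ because $\cG$ and $A_3$ are globally generated. If $i=1$, it exists because $H+x\zeta$ is big on $\PP(A_1)$.
\end{proof}

\subsection{The log discrepancy}

For an ample class $M$ on $X$, set
$$
S_M(v)=\frac1{M^N}\int_0^\infty\vol(M;v\geqslant t)\,dt.
$$
This is a $C^1$ function of $M$ \cite{BJ23}. The $\beta$-invariant of Dervan and Legendre, which is also the main tool in \cite{ACC}, is
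\begin{equation}\label{e:beta}
\beta_M(v)=A_X(v)+\frac{d}{dt}S_{M+tK_X}(v)\Big|_{t=0},
\end{equation}
where $A_X(v)$ is the log discrepancy. With the normalisation \eqref{e:DF}, the Donaldson--Futaki invariant of a test configuration with integral central fibre equals the $\beta$-invariant of its valuation \cite{DL,BJ23}. So $\beta_L(v)=0$.

Let $\kappa\in\Lambda$ have component $-K_B-\det\cE$ in $\Pic(B)$, degree $\mathrm{rank}(A_i)$ in each block $A_i$, and degree one in the other blocks. Its class is $-K_X$.

\begin{lemma}\label{l:A}
We have $A_X(v)=\psi(\kappa)$.
\end{lemma}

\begin{proof}
Let $S_M(\psi)$ be the limit of the mean of $\psi/k$ on $\ini H^0(X,kM)$. Compose $\ini$ with a torus-invariant flag valuation on $X_0$. Then $\psi$ becomes a non-negative linear function on the global Okounkov body of $X$. By the Brunn--Minkowski inequality, the function $(M^NS_M(\psi))^{1/(N+1)}$ is concave in $M$.

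By Lemma~\ref{l:all}, it is bounded below by the differentiable function $(M^NS_M(v))^{1/(N+1)}$. The two agree at $L$. Hence $S_M(\psi)$ is differentiable at $L$, with the same derivative as $S_M(v)$.

Now let $M$ be ample on $X_0$. The degree in a single block is the order of vanishing along a smooth subvariety of $X_0$, whose codimension is the corresponding degree of $\kappa$. This valuation defines a product test configuration. By \eqref{e:beta} and linearity, the mean of $\psi$ on $\chi(X_0,kM)$ is
$$
kS_M(\psi)-\frac12\Big(\psi(\kappa)+\frac d{dt}S_{M+tK_X}(\psi)\Big|_{t=0}\Big)+O(1/k).
$$
By equivariant Riemann--Roch, both coefficients are rational functions of $M$ that are regular at $L$. Since $L$ lies in the closure of the ample cone of $X_0$, the formula also holds at $M=L$. There the constant term vanishes, by Lemma~\ref{l:futaki}. Comparing this with $\beta_L(v)=0$ proves the lemma.
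\end{proof}

\subsection{Lifting sections}

Choose $k$ and an ample $\theta\in\Pic(B)$ such that $kL+\theta$ is $N+2$ times a very ample divisor on $X_0$. Set
$$
M=K_X+kL+\theta.
$$
By \cite{EL}, this divisor is very ample on $X_0$, and its section ring on $X_0$ is generated in degree one.

\begin{lemma}\label{l:lift}
Every non-zero homogeneous $s_0\in H^0(X_0,M)$ is the leading term of a section $s\in H^0(X,M)$ with $v(s)=\psi(s_0)$.
\end{lemma}

\begin{proof}
We use standard properties of multiplier ideals \cite{Laz}. Let $\gamma$ be the multidegree of $s_0$, and set $\pi=(\gamma+\kappa-\theta)/k$. All its block degrees are positive, so it is an interior point of $\Pi$. Sections of multidegree $l\pi$ are sections of $lL_\pi$ on
$$
Y=\PP(A_1)\times_B\PP(A_2)\times_B\PP(A_3),\qquad L_\pi=H_B+\sum_{i=1}^3\pi_i\zeta_i,
$$
where the $\zeta_i$ are the tautological classes. The class $L_\pi$ is ample, since $\pi_1+\pi_2+\pi_3<1+a$.

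Fix a small rational $\varepsilon>0$. Let $U_l$ be the part of $\cF^{l(\psi(\pi)-\varepsilon)}Q_l$ of multidegree $l\pi$. Since $G=\psi$, the graded series $U_\bullet$ has the same volume as $L_\pi$. Its asymptotic multiplier ideal with coefficient $k$ is trivial. Otherwise, there would be a point at which every member of every $U_l$ has multiplicity at least $l/k$, and this would decrease the volume.

So, for a large divisible $l$, there is $s'\in R_l$ with $v(s')\geqslant l(\psi(\pi)-\varepsilon)$ such that $\ini(s')\in U_l$ and $\frac kl\mathrm{div}(\ini s')$ is klt on $Y$. On $X$ and $X_0$, respectively, set
$$
D=(1-\varepsilon)\tfrac kl\,\mathrm{div}(s'),\qquad D_0=(1-\varepsilon)\tfrac kl\,\mathrm{div}(\ini s').
$$

We claim that $s_0$ lies in the multiplier ideal $\mathcal J(X_0,D_0)$. The variety $X_0$ is a free torus quotient of an open subset of the total space of $\cE_0^\vee\oplus\cO^{\oplus(r+m+3)}$ over $B$. Blow up the zero locus of each block in this total space. The result is the total space of a sum of line bundles over $Y$. Along the coordinate divisor of the $i$-th block, the relative canonical divisor has coefficient $\kappa_i-1$, the section $s_0$ has order $\gamma_i$, and $D_0$ has coefficient $(1-\varepsilon)(\gamma_i+\kappa_i)$. The rest of $D_0$ is pulled back from a klt divisor on $Y$. This proves the claim.

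Choose $\varpi$ as in \S~\ref{ss:leading} for the classes $M$ and $lL$. Let $\mathcal D$ be the equivariant extension of $D$ to $\cX_\varpi$, so that $\mathcal D|_{X_0}=D_0$. The class
$$
M-K_{\cX_\varpi}-\mathcal D\sim_\Q\varepsilon kL+\theta
$$
is ample over $\mathbb A^1$. Take a log resolution $\phi\colon\mathcal Y\to\cX_\varpi$ of $X_0+\mathcal D$, and let $\widetilde X_0$ be the strict transform of $X_0$. By Kawamata--Viehweg vanishing, sections of
$$
K_{\mathcal Y}+\widetilde X_0+\phi^*(M-K_{\cX_\varpi}-X_0)-\lfloor\phi^*\mathcal D\rfloor
$$
extend from $\widetilde X_0$ to $\mathcal Y$. Thus $s_0$ extends to a section of $M\otimes\mathcal J(\cX_\varpi,\mathcal D)$, which we may take to be a $\Gm$-eigenvector.

Its restriction $s$ to $X$ has leading term $s_0$ and lies in $\mathcal J(X,D)$. Hence
$$
v(s)+A_X(v)>v(D)\geqslant(1-\varepsilon)\big(\psi(\gamma)+\psi(\kappa)-k\varepsilon\big).
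$$
By Lemmas~\ref{l:all} and~\ref{l:A}, we get $\psi(\gamma)-O(\varepsilon)<v(s)\leqslant\psi(\gamma)$. Since $v(s)$ is an integer, equality holds for small $\varepsilon$.
\end{proof}

To pass to other line bundles, we use a family over $\mathbb A^2$, in the spirit of \cite{LWX}.

\begin{lemma}\label{l:linear}
Let $M'\in\Pic(X)$ satisfy $H^1(X_0,M')=0$. Then the jumping numbers of $v$ on $H^0(X,M')$ are the values of $\psi$ on a homogeneous basis of $H^0(X_0,M')$.
\end{lemma}

\begin{proof}
Lift a homogeneous basis of $H^0(X_0,M)$ by Lemma~\ref{l:lift}, and choose $\varpi$ as in \S~\ref{ss:leading} for the class $M$. For each $l$, choose products $s$ of these lifts whose leading terms form a basis of $H^0(X_0,lM)$. These products form a basis of $H^0(X,lM)$. It is adapted to the filtration defined by $\varpi$. By Lemma~\ref{l:all}, it is also adapted to $v$, with jumping numbers $\psi(\ini s)$.

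The Rees algebra of the two filtrations is therefore free over $\C[t_1,t_2]$, with basis $t_1^{-v(s)}t_2^{\varpi(\ini s)}s$. It is generated in degree one, and its fibre at the origin is the section ring of $(X_0,M)$. It defines a flat projective $\Gm^2$-equivariant family $\mathfrak X\to\mathbb A^2$. The central fibre $X_0$ is smooth, so the whole family is smooth. The divisor $t_1=0$ induces the valuation $v$, and the first factor $\Gm$ acts on $X_0$ by $\psi$.

Since $\mathfrak X$ is smooth, every line bundle $M'$ on $X$ extends to a linearised line bundle on $\mathfrak X$. Its restriction to $X_0$ is $M'$, because the family is $\cX_\varpi$ over $t_1=1$ and is a product over $t_2=0$. If $H^1(X_0,M')=0$, then a homogeneous basis of $H^0(X_0,M')$ lifts to a basis of eigensections of the direct image on $\mathbb A^2$. Restricted to $X$, this basis is adapted to $v$, with jumping numbers $\psi(s_0)+c(M')$. Here $c(M')$ is the difference between two linearisations, and it is additive in $M'$.

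If $M'$ is sufficiently ample on $X_0$, then both $v$ and $\psi$ have minimum zero on sections, so $c(M')=0$. Such classes generate the Picard group. Hence $c=0$.
\end{proof}

\subsection{Proof of the Main Theorem}

By Lemma~\ref{l:fano} and Proposition~\ref{p:semi}, it remains to show that our test configuration with $\DF=0$ is a product.

Since $v$ is trivial on $\C(B)$, the conditions $v\geqslant\mu$ define saturated subsheaves $\cE^\mu\subset\cE$. Apply Lemma~\ref{l:linear} to $\zeta+lH_B$ for large divisible $l$. It shows that $\cE^\mu$ has the same Hilbert polynomial as $\bigoplus_{\psi(A_i)\geqslant\mu}A_i$. In particular, every non-zero $\cE^\mu$ has the same slope as $\cE$.

By stability, $\cE^\mu\cap A_1$ is $0$ or $A_1$. In the first case, $\cE^\mu$ is reflexive and agrees in codimension one with a summand of $A_2\oplus A_3$, so it is a sum of copies of $A_2$. Since $\Hom(A_2,\cG)=0$, it is $0$ or $A_3$. In the second case, it is the preimage of a summand of $A_2\oplus A_3$. So every proper non-zero step of the filtration is one of the following subbundles:
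$$
A_1,\qquad A_1\oplus A_3,\qquad A_3,\qquad\text{a complement of $A_3$ in $\cE$}.
$$
If one of the first two occurs, then $\gr\cE\simeq\cE_0$. Otherwise, the filtration splits.

Choose bases of $H^0(X,h)=\langle y_j\rangle$ and $H^0(X,\xi)=\langle z_i\rangle$ adapted to $v$. Let $w$ be the monomial valuation over $\C(B)$ that agrees with $v$ on these bases, on $u$, and on an adapted basis of the generic fibre of $\cE$. Then $w\leqslant v$ on sections.

The line bundles $h$, $\xi$ and $\xi-\zeta+h$ have no first cohomology on $X_0$. By Lemma~\ref{l:linear}, the weights of $w$ are those of $\psi$, up to permutations within each group of blocks. The filtration by $w$ on the direct image of $lM$ on $B$ has a refinement whose quotients are the bundles $\theta'\otimes S^{d_1}A_1\otimes S^{d_2}A_2\otimes S^{d_3}A_3$ that occur for $X_0$. For large $l$, these have no higher cohomology, and their Euler characteristics are symmetric in the $d_i$. Thus $w$ and $\psi$ have the same jumping numbers in class $lM$. By Lemma~\ref{l:linear}, so does $v$. Since $w\leqslant v$, we conclude that $w=v$.

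Suppose that $\gr\cE\simeq\cE_0$. Then $\gr_vR$ is a finitely generated subalgebra of the section ring of $(X_0,L)$, of volume $L^N$. Some Veronese subalgebra is generated by a linear subsystem of $|kL|$. Resolve its base locus by $\phi$, and let $E$ be the fixed divisor. Then
$$
\vol(\phi^*(kL)-E)=\vol(\phi^*(kL)).
$$
Subtracting a non-zero effective divisor from a nef and big divisor strictly decreases its volume \cite[Theorem~A]{FKL}. So $E=0$, and $L$ is semiample on $X_0$. This contradicts Proposition~\ref{p:data}(3).

Therefore the filtration of $\cE$ splits. Then $v=w$ is induced by a $\Gm$-action on $X$, and $(\cX,\mathcal L)$ is a product test configuration. Hence $(X,L)$ is K-polystable. \qed

\medskip

The Corollary follows from the Main Theorem and the Matsushima--Lichnerowicz theorem.

\end{document}
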